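\documentclass[a4paper]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\newcommand{\F}{\mathcal{F}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\SH}{\mathit{SH}}

\begin{document}

\title{\textbf{Null-homologous exact Lagrangians and odd-dimensional spheres}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Y.~Li proved that an odd-dimensional Lagrangian sphere in a Weinstein manifold $M^{2n}$ with $c_1(M)=0$ is homologically essential, provided that $M$ has a cyclic dilation of small slope. We determine the dimensions in which this Floer theoretic hypothesis can be dropped. For $n\equiv1$ mod $4$ it is superfluous. For every $n\equiv3$ mod $4$ we construct a Weinstein manifold with $c_1=0$ containing a null-homologous Lagrangian sphere, and for $n\geq7$ our example even has a dilation. We also find exact Lagrangian tori with vanishing Maslov class in contractible Weinstein manifolds of every dimension $2n\geq4$. These examples disprove the folklore conjecture that such Lagrangians have primitive homology classes, as well as the regular Lagrangian conjecture. They are built from two-dimensional foliations of manifolds with boundary.
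\end{abstract}

\section{Introduction}

An embedded closed curve in a Liouville surface cannot be both exact and null-homologous, since the region it bounds would have zero area. It is a basic problem to decide whether anything of this kind survives in higher dimensions. For Weinstein manifolds the expected answer is the following, see \cite[Section 5]{el} and \cite[Conjecture 1]{li}.

\begin{conjecture}[folklore]\label{conjecture:primitive}
In a Weinstein manifold $M^{2n}$, every closed, connected, oriented, exact Lagrangian submanifold with vanishing Maslov class represents a primitive class in $H_n(M;\Z)$.
\end{conjecture}

This holds for cotangent bundles \cite{ab}. Odd-dimensional spheres form a natural test case, because their self-intersection numbers give no information. Seidel treated them in $A_m$ Milnor fibers \cite{se1}, and then \cite{se2} in manifolds carrying a suitable \textit{dilation} in the sense of Seidel-Solomon \cite{ss}. Li \cite{li} extended the latter approach to the much larger class of manifolds with \textit{cyclic dilations}. Both arguments need the dilation to be visible in the Floer cohomology of a Hamiltonian of small slope.
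\bigskip

In this paper we ask what remains true without these assumptions. The answer depends on $n$ modulo $4$. If $n\equiv1$, then Lagrangian spheres are always essential when $c_1(M)=0$, for a topological reason. If $n\equiv3$, they can be null-homologous, and for $n\geq7$ this happens even in the presence of a dilation, see Theorem \ref{theorem:main}. With tori in place of spheres, Conjecture \ref{conjecture:primitive} fails for every $n\geq2$.

The idea is to prescribe the null-homology first. We begin with a compact manifold $C$ foliated by non-compact surfaces, and thicken it to a symplectic manifold. Stokes' theorem does not apply to the leaves, so a leafwise area form can have one primitive which is convex along $\partial C$ and another which vanishes there. Roughly speaking, the first makes the thickening Weinstein and the second makes $\partial C$ an exact Lagrangian.
\bigskip

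Section \ref{section:results} states the results and compares them with earlier work. Section \ref{section:preliminary} collects the algebraic facts we use. The geometric construction is in Section \ref{section:foliation}. In Section \ref{section:Lag} we apply it to explicit foliations, obtaining tori and a $3$-sphere, and we deal with the case $n\equiv1$ mod $4$. Section \ref{section:dilation} produces the higher dimensional spheres together with their dilations. Floer theory is used only to establish these dilations and the Morita equivalence behind them.

\section{Background and results}\label{section:results}

We fix a field $\K$ of characteristic $0$. A Weinstein manifold will always be the completion of a compact Weinstein domain. When $c_1(M)=0$, gradings and Maslov classes refer to a trivialization of the canonical bundle $K_M$. Liouville domains which are homotopic have exact symplectomorphic completions \cite[Proposition 11.8]{ce}, so closed exact Lagrangians can be carried along such homotopies.

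\subsection{Dilations and spheres}

A \textit{dilation} is a class in $\SH^1(M)$ which the BV operator $\Delta$ sends to $1$. A \textit{cyclic dilation} is a class in $\SH^1_{S^1}(M)$ which the connecting map of the Gysin sequence sends to an invertible element of $\SH^0(M)$. Every dilation gives a cyclic dilation. Following \cite{li}, $M$ has \textit{property} $(\widetilde{\mathrm{H}})$ if a cyclic dilation exists already in $\mathit{HF}^1_{S^1}(2\ell)$, where $\ell>0$ is smaller than all periods of the Reeb flow and $2\ell$ is not a period.

\begin{theorem}[Li \cite{li}]\label{theorem:Li}
Let $n\geq3$ be odd, and let $M^{2n}$ be a Weinstein manifold with $c_1(M)=0$ which has a cyclic dilation and property $(\widetilde{\mathrm{H}})$. Then $[L]\neq0$ in $H_n(M;\K)$ for every Lagrangian sphere $L\subset M$.
\end{theorem}

Our main result is as follows.

\begin{theorem}\label{theorem:main}
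Let $n\geq3$ be odd.
\begin{itemize}
\item[(i)] If $n\equiv1$ mod $4$, then in any Weinstein manifold $M^{2n}$ with $c_1(M)=0$, the class of any Lagrangian sphere is an odd multiple of a primitive class. In particular, it is nonzero in $H_n(M;\K)$.
\item[(ii)] If $n\equiv3$ mod $4$, there is a Weinstein manifold $M^{2n}$ with $c_1(M)=0$ which contains a Lagrangian sphere $L$ with $[L]=0$ in $H_n(M;\Z)$.
\item[(iii)] If $n\equiv3$ mod $4$ and $n\geq7$, the manifold in (ii) can be chosen so that its wrapped Fukaya category is Morita equivalent to that of $T^\ast S^n$, and so that it has a dilation.
\end{itemize}
\end{theorem}

Part (i) is a short application of classical work of Brown and Peterson \cite{bp1,bp2} on the Kervaire invariant. It is proved in Section \ref{section:spheres}, as is the case $n=3$ of (ii). The remaining statements are proved in Section \ref{section:dilation}. We do not know whether (iii) holds for $n=3$.

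It is left open in \cite[Section 5.4]{li} whether a manifold with a cyclic dilation can violate $(\widetilde{\mathrm{H}})$. Theorems \ref{theorem:Li} and \ref{theorem:main} answer this.

\begin{corollary}
For each $n\geq7$ with $n\equiv3$ mod $4$, there is a Weinstein manifold of dimension $2n$ with $c_1=0$ which has a dilation but does not have property $(\widetilde{\mathrm{H}})$.
\end{corollary}

\subsection{Regular Lagrangians}

The next result, proved in Section \ref{section:tori}, disproves Conjecture \ref{conjecture:primitive} in all dimensions except that of surfaces.

\begin{theorem}\label{theorem:tori}
For each $n\geq2$, there is a contractible Weinstein manifold of dimension $2n$ which contains an exact Lagrangian torus with vanishing Maslov class. For $n\geq3$ it is diffeomorphic to $\R^{2n}$.
\end{theorem}

Eliashberg, Ganatra and Lazarev \cite{egl} call a Lagrangian \textit{regular} if the Liouville vector field can be made tangent to it by a Weinstein homotopy which keeps it Lagrangian. The regular Lagrangian conjecture asserts that all exact Lagrangians in Weinstein domains are regular. Non-regular Lagrangians were known in cobordisms with negative ends, see for instance \cite{mu}, while the case of domains is recorded as open in \cite{brw}. If $L$ is closed and regular, then $M$ is obtained from $D^\ast L$ by attaching Weinstein handles \cite{egl}. Hence $H_{n+1}(M,L)=0$, and $H_n(L)\rightarrow H_n(M)$ is injective. We conclude:

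\begin{corollary}
Non-regular closed exact Lagrangians exist in Weinstein domains of every dimension $2n\geq4$.
\end{corollary}

\subsection{Foliations}

Let $C$ be a compact, connected, oriented $(n+1)$-manifold with boundary, and let $\F$ be a smooth foliation of $C$ by oriented surfaces, transverse to $\partial C$. Write $\xi=T\F$. A \textit{leafwise form} is a smooth section of $\Lambda^\ast\xi^\ast$, and $d_\F$ is the exterior derivative along the leaves.

\begin{definition}\label{definition:admissible}
The foliation $\F$ is admissible if there is a leafwise $1$-form $\beta_0$, vanishing near $\partial C$, such that $d_\F\beta_0\geq0$ and every leaf meets both $\partial C$ and the open set $\{d_\F\beta_0>0\}$. It is graded if $\xi$ has a nowhere vanishing section which points outwards along $\partial C$.
\end{definition}

\begin{theorem}\label{theorem:foliation}
If $\F$ is admissible, there are a Weinstein manifold $M^{2n}$ and an embedding $\iota:C\rightarrow M$ which is a homotopy equivalence, such that $L=\iota(\partial C)$ is an exact Lagrangian. In particular $[L]=0$. If $\F$ is also graded, then $K_M$ has a trivialization for which the Maslov class of $L$ vanishes.
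\end{theorem}

Several ingredients have a history. Exact forms which are positive on the leaves go back to Sullivan \cite{su}, and our thickening is a version of Gotay's coisotropic neighborhood \cite{got}. For closed $3$-manifolds, Liouville structures on thickenings were obtained from Anosov flows by Mitsumatsu \cite{mi}, and from foliations without invariant transverse measures by Massoni \cite{ma}. Exact tori in some domains of this type were found by Cieliebak, Lazarev, Massoni and Moreno \cite{clmm}. Those domains have nonzero third homology, so they are never Weinstein. The point of Theorem \ref{theorem:foliation} is that the thickening becomes Weinstein once every leaf reaches the boundary.

\section{Algebraic preliminaries}\label{section:preliminary}

\subsection{A secondary operation}

In this subsection cohomology has coefficients in $\Z/2$.

\begin{theorem}[Brown-Peterson \cite{bp1,bp2}]\label{theorem:BP}
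Let $n\geq5$ and $n\equiv1$ mod $4$. The relation $\mathit{Sq}^{n+1}=\mathit{Sq}^2\mathit{Sq}^{n-1}+\mathit{Sq}^1\mathit{Sq}^2\mathit{Sq}^{n-2}$ gives a natural secondary operation
\begin{equation}
\mathfrak{q}:H^n(X)\cap\ker\mathit{Sq}^{n-1}\cap\ker\mathit{Sq}^2\mathit{Sq}^{n-2}\rightarrow\frac{H^{2n}(X)}{\mathit{Sq}^2H^{2n-2}(X)+\mathit{Sq}^1H^{2n-1}(X)},
\end{equation}
which satisfies $\mathfrak{q}(u_1+u_2)=\mathfrak{q}(u_1)+\mathfrak{q}(u_2)+u_1u_2$.
\end{theorem}

\subsection{Wrapped Fukaya categories of sectors}\label{section:sectors}

Near its boundary, a Liouville sector $X$ has the form $F\times T^\ast[0,\varepsilon)$, where the Liouville manifold $F$ is called its symplectic boundary. Taking products with a cotangent fiber gives a functor $\W(F)\rightarrow\W(X)$. We call $X$ \textit{Weinstein} if $F$ and the convex completion of $X$ are Weinstein up to deformation. This property is preserved by products with Weinstein manifolds, and by gluing two sectors along a common boundary component \cite{av,el}.

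We consider $A_\infty$-categories over $\K$ up to Morita equivalence, so functors may take values in perfect modules. Write $D(\A)$ for the derived $\infty$-category of all $\A$-modules. A functor $\A\rightarrow\B$ is a \textit{homological epimorphism} if the restriction $D(\B)\rightarrow D(\A)$ is fully faithful. Equivalently, $\B\otimes^L_\A\B\rightarrow\B$ is a quasi-isomorphism, so tensor products of homological epimorphisms are again such. We need four known results.
\begin{itemize}
\item[(W1)] If Weinstein sectors $X_1,X_2$ are glued along a common component $F$ of their symplectic boundaries, then $\W(X_1\cup_FX_2)$ is the homotopy pushout of $\W(X_1)\leftarrow\W(F)\rightarrow\W(X_2)$ \cite[Theorem 1.28]{gps}.
\item[(W2)] For a Weinstein sector $X$ and a Weinstein manifold $F$, the K\"unneth functor $\W(X)\otimes\W(F)\rightarrow\W(X\times F)$ is a Morita equivalence, compatible with inclusions of sectors \cite[Theorems 1.5 and 1.13]{gps}.
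\item[(W3)] Let $F'$ be the completion of a Liouville subdomain of $F$, where $F$ and $F'$ are each Weinstein up to deformation. The \textit{Viterbo sector} $V(F,F')$ is obtained from $F\times\mathbb{C}$ by removing standard neighborhoods of the Liouville hypersurfaces given by $F$ at $-\infty$ and by $F'$ at $+\infty$. Then $\W(F')\rightarrow\W(V(F,F'))$ is a Morita equivalence \cite{gps}, and $\W(F)\rightarrow\W(V(F,F'))$ is a homological epimorphism \cite[Theorem 1.8]{sy}. The cobordism between $F'$ and $F$ need not be Weinstein.
\item[(W4)] For a Weinstein manifold $M^{2n}$ with $c_1=0$, the open-closed map identifies the Hochschild homology of $\W(M)$, shifted by $n$, with $\SH^\ast(M)$. Up to sign it takes Connes' operator to $\Delta$ \cite{ga1,ga2}, see also \cite[Sections 2.3 and 4.3]{li}.
\end{itemize}

\subsection{Joins of categories}

Given functors $e_i:\A_i\rightarrow\K$ for $i=1,2$, put
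\begin{equation}
\A_1\ast\A_2:=\mathrm{hocolim}\left(\A_2\xleftarrow{e_1\otimes\mathrm{id}}\A_1\otimes\A_2\xrightarrow{\mathrm{id}\otimes e_2}\A_1\right).
\end{equation}

\begin{lemma}\label{lemma:join}
Let $v_i:\A_i\rightarrow\B_i$ be homological epimorphisms, and let $e_i:\B_i\rightarrow\K$ be nonzero functors. Form $\A_1\ast\A_2$ using $e_i\circ v_i$. Then $\A_1\ast\A_2\rightarrow\B_1\ast\B_2$ is a Morita equivalence.
\end{lemma}
\begin{proof}
Regard $D(\B_i)$ as a full subcategory of $D(\A_i)$. It is closed under shifts, direct sums and retracts, and it contains the nonzero module $P_i=e_i^\ast\K$. Passing to modules turns homotopy pushouts into homotopy pullbacks. Thus a module over $\A_1\ast\A_2$ consists of modules $N_i\in D(\A_i)$ and an equivalence
\begin{equation}\label{eq:matching}
N_1\boxtimes P_2\simeq P_1\boxtimes N_2.
\end{equation}
The restriction $D(\B_1\ast\B_2)\rightarrow D(\A_1\ast\A_2)$ is fully faithful, being a pullback of fully faithful functors.

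To see that it is essentially surjective, evaluate (\ref{eq:matching}) at an object $x$ of $\A_2$ with $P_2(x)\not\simeq0$. This gives $N_1\otimes P_2(x)\simeq P_1\otimes N_2(x)$. As $\K$ is a field, $N_1$ is a retract of a sum of shifts of $P_1$, so it lies in $D(\B_1)$. By symmetry $N_2\in D(\B_2)$. The equivalence (\ref{eq:matching}) then comes from $D(\B_1\otimes\B_2)$, because $v_1\otimes v_2$ is a homological epimorphism.
\end{proof}

\section{Weinstein structures from foliations}\label{section:foliation}

This section proves Theorem \ref{theorem:foliation}. Let $\F$ be admissible. The flow of an outward pointing section of $\xi$ gives a collar of $\partial C$, with coordinate $s\leq0$. On it $\xi$ has a positive frame of commuting vector fields $(\partial_s,R)$, where $R$ is a vector field on $\partial C$.

\subsection{Two leafwise Liouville forms}

Every embedded arc in a leaf is the axis $\{z_2=0,y=0\}$ of an arbitrarily thin foliated chart
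\begin{equation}\label{eq:chart}
(z_1,z_2,y)\in[0,1]\times[-1,1]\times D^{n-1},
\end{equation}
whose plaques $\{y=\mathrm{const}\}$ are oriented by $dz_1\wedge dz_2$. If the arc meets the boundary transversely at one endpoint and nowhere else, the chart can be taken to meet the boundary exactly in the corresponding face.

\begin{lemma}\label{lemma:beta}
There is a leafwise $1$-form $\beta$ with $d_\F\beta>0$ on $C$ and $\beta(R)=0$ along $\partial C$.
\end{lemma}
\begin{proof}
Let $O=\{d_\F\beta_0>0\}$ and $x\in C\setminus O$. Since the leaf of $x$ meets $O$, there is a chart (\ref{eq:chart}) with $\{z_1\geq\frac12\}\subset O$ whose axis passes through $x$. If $x\in\partial C$, we take $z_1(x)=0$. Otherwise we take $z_1(x)>0$ and keep the chart in the interior.

Choose a function $g(z_1)$ which vanishes at $0$ and near $1$, with $g'\geq0$ on $[0,\frac12]$ and $g'(z_1(x))>0$. If $x\notin\partial C$, let it also vanish near $0$. Choose a bump function $\chi(z_2,y)\geq0$ which is positive at the origin. The form $\beta_x=g\chi\,dz_2$ extends by zero to $C$ and vanishes along $\partial C$. Its differential $g'\chi\,dz_1\wedge dz_2$ is non-negative outside $O$ and positive at $x$. By compactness, a finite sum $\beta_1$ of such forms has $d_\F\beta_1>0$ on a neighborhood of $C\setminus O$. Take $\beta=\beta_0+\delta\beta_1$ with $\delta>0$ small.
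\end{proof}

Extend the collar to obtain a foliated manifold $C^+=C\cup([0,\tau]\times\partial C)$, and extend $\beta$ to it. For small $\tau$ we still have $d_\F\beta>0$. Fix a Riemannian metric on $C^+$ for which $(\partial_s,R)$ is orthonormal where $s\geq0$. It gives the leaves a complex structure $j$, an area form $\sigma$, a gradient $\nabla_\F$ and a Laplacian $\Delta_\F$. For a function $f$, put $d^cf=-d_\F f\circ j$. Then
\begin{equation}\label{eq:dc}
d^cf=i_{\nabla_\F f}\sigma,\qquad d_\F d^cf=(\Delta_\F f)\sigma.
\end{equation}

\begin{lemma}\label{lemma:phi}
For every $\delta>0$ there is a function $\varphi$ on $C^+$ such that
\begin{equation}
\Delta_\F\varphi>0,\qquad|\nabla_\F\varphi|\leq\delta\Delta_\F\varphi,\qquad\partial_s\varphi|_{\partial C^+}>0,\qquad\max_C\varphi<\min_{\partial C^+}\varphi.
\end{equation}
\end{lemma}
\begin{proof}
Let $x\in C^+$. Since its leaf meets the boundary, there is a chart (\ref{eq:chart}) meeting $\partial C^+$ in the face $\{z_1=1\}$, whose axis contains $x$, with $z_1(x)>\frac12$. The function $l=z_1-\frac12-z_2^2$ has no leafwise critical points. Put $h(l)=\exp(Bl-1/l)$ for $l>0$, and $h(l)=0$ for $l\leq0$. For $B,l>0$ we have $h'>0$ and
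\begin{equation}
\frac{h''}{h'}=B+l^{-2}-\frac{2l^{-3}}{B+l^{-2}}\geq B+l^{-2}-2l^{-1}\geq B-1.
\end{equation}
Hence for large $B$, the function $\Delta_\F h(l)=h''|\nabla_\F l|^2+h'\Delta_\F l$ is positive wherever $l>0$. Multiply $h(l)$ by a non-negative bump function of $y$ which is positive at $0$, and extend by zero. The result has non-negative Laplacian everywhere and positive Laplacian at $x$.

A finite sum $u$ of such functions has $\Delta_\F u>0$ on $C^+$. After adding a steep convex function of $s$ which vanishes for $s\leq0$, it also satisfies the last two conditions of the lemma. These properties pass to $\varphi=e^{ku}$ for any $k>0$. Finally,
\begin{equation}
\frac{|\nabla_\F\varphi|}{\Delta_\F\varphi}=\frac{|\nabla_\F u|}{\Delta_\F u+k|\nabla_\F u|^2}\leq\frac{1}{2\sqrt{k\Delta_\F u}},
\end{equation}
which is at most $\delta$ for large $k$.
\end{proof}

\subsection{The Liouville structure}

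Take $\varphi$ as in Lemma \ref{lemma:phi} and put $\alpha=d^c\varphi$. Consider the affine subbundle
\begin{equation}
E:=\left\{(x,p)\in T^\ast C^+\,:\,p|_{\xi_x}=\alpha_x\right\},\qquad\pi:E\rightarrow C^+.
\end{equation}
It has dimension $2n$. Let $\lambda$ be the restriction of the tautological $1$-form to $E$. In a foliated chart, with $\alpha=\alpha_1dz_1+\alpha_2dz_2$, we have
\begin{equation}\label{eq:local}
\begin{split}
\lambda&=\alpha_1dz_1+\alpha_2dz_2+\sum_ip_idy_i,\\
d\lambda&=(\partial_{z_1}\alpha_2-\partial_{z_2}\alpha_1)\,dz_1\wedge dz_2+\sum_{i,k}\partial_{y_i}\alpha_k\,dy_i\wedge dz_k+\sum_idp_i\wedge dy_i.
\end{split}
\end{equation}
The middle term does not contribute to $(d\lambda)^n$, so $d\lambda$ is symplectic because $d_\F\alpha>0$. By (\ref{eq:dc}) and (\ref{eq:local}), the Liouville vector field is
\begin{equation}\label{eq:Z}
Z=\zeta+\sum_i\Big(p_i+\sum_k\zeta^k\partial_{y_i}\alpha_k\Big)\partial_{p_i},\qquad\zeta=\sum_k\zeta^k\partial_{z_k}:=\frac{\nabla_\F\varphi}{\Delta_\F\varphi}.
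\end{equation}

Let $\eta=\xi^\perp\subset TC^+$, and extend $\alpha$ by zero on $\eta$. The map $(x,p)\mapsto w:=p-\alpha_x$ identifies $E$ with the annihilator of $\xi$, which the metric identifies with $\eta$.

\begin{lemma}\label{lemma:Liouville}
If $\delta$ in Lemma \ref{lemma:phi} is small, then for all large $r$ the set $\{|w|\leq r\}\subset E$, with its corners rounded, is a Liouville domain $W$.
\end{lemma}
\begin{proof}
The field $Z$ points outwards over $\partial C^+$, since $\partial_s\varphi>0$ there. In a chart, write $w=\sum w_idy_i$ and $|w|^2=\sum g^{ik}w_iw_k$. By (\ref{eq:Z}), $Zw_i-w_i$ is a function of $(z,y)$ only. Using finitely many charts, we get
\begin{equation}
Z|w|^2\geq\left(2-c_0|\zeta|\right)|w|^2-c_0'|w|.
\end{equation}
Here $c_0$ bounds the leafwise derivatives of $g^{ik}$ and is independent of $\varphi$, while $c_0'$ may depend on $\varphi$. Choose $\delta$ with $c_0\delta\leq1$. Then $Z|w|^2>0$ whenever $|w|>c_0'$.
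\end{proof}

\subsection{The Weinstein structure}

\begin{proposition}\label{proposition:Weinstein}
The Liouville domain $(W,\lambda)$ is homotopic to a Weinstein domain.
\end{proposition}
\begin{proof}
Choose a metric connection on $\eta$. A tangent vector to $E$ is then a triple $v=(a,b,c)\in\xi\oplus\eta\oplus\eta$, where $d\pi(v)=a+b$ and $c$ is the vertical part. We have $\lambda(v)=\alpha(a)+\langle w,b\rangle$. By (\ref{eq:local}), $d\lambda((0,0,c),v')=\langle c,b'\rangle$, and $d\lambda(v,v')=d_\F\alpha(a,a')$ when $b=b'=0$. So on the compact set $W$,
\begin{equation}\label{eq:estimate}
d\lambda(v,v')=(\Delta_\F\varphi)\sigma(a,a')+\langle c,b'\rangle-\langle c',b\rangle+O\left(|a||b'|+|a'||b|+|b||b'|\right).
\end{equation}
For $0<\varepsilon<1$ define an almost complex structure, a norm and a function by
\begin{equation}
J(a,b,c)=\left(ja,\varepsilon c,-\varepsilon^{-1}b\right),\qquad\|v\|^2=|a|^2+\varepsilon^{-1}|b|^2+\varepsilon|c|^2,\qquad\Phi=\varphi\circ\pi+\frac{\varepsilon}{2}|w|^2.
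\end{equation}
Note that $J$ preserves the norm. From $d\Phi(v)=d\varphi(a+b)+\varepsilon\langle w,c\rangle$ we obtain
\begin{equation}
\lambda_\varepsilon:=-d\Phi\circ J=\lambda-\varepsilon\kappa,\qquad\text{where }\kappa(a,b,c)=d\varphi(c).
\end{equation}
The $1$-form $\kappa$ does not depend on $\varepsilon$. It is constant on each fiber of $\pi$, so $d\kappa$ vanishes on pairs of vertical vectors. Since $|a|\leq\|v\|$, $|b|\leq\varepsilon^{1/2}\|v\|$ and $|c|\leq\varepsilon^{-1/2}\|v\|$, both $\varepsilon\,d\kappa(v,v')$ and the error term in (\ref{eq:estimate}) are $O(\varepsilon^{1/2})\|v\|\|v'\|$. Therefore
\begin{equation}
d\lambda_\varepsilon(v,Jv)=(\Delta_\F\varphi)|a|^2+\varepsilon^{-1}|b|^2+\varepsilon|c|^2+O(\varepsilon^{1/2})\|v\|^2,
\end{equation}
with constants independent of $\varepsilon$.

Fix $\varepsilon$ so small that $d\lambda_\varepsilon$ tames $J$ on $W$, and that the segment from $\lambda$ to $\lambda_\varepsilon$ is a homotopy of Liouville domains. Both properties persist if $\Phi$ is replaced by a $C^2$-close Morse function $\Phi'$, and $\lambda_\varepsilon$ by $\lambda'=-d\Phi'\circ J$. The Liouville field $Z'$ of $\lambda'$ satisfies $d\Phi'=d\lambda'(Z',J\,\cdot)$. Hence $|d\Phi'|$ is bounded by a multiple of $|Z'|$, and $d\Phi'(Z')$ is at least a positive multiple of $|Z'|^2$. This says that $Z'$ is gradient-like for $\Phi'$.

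It remains to make the function constant on $\partial W$. In a collar $(-t_0,0]\times\partial W$ where $Z'=\partial_t$, add $g(t)(m-\Phi'|_{\partial W})$ to $\Phi'$. Here $m>\max\Phi'$, and $g$ is non-decreasing, zero near $-t_0$, with $g(0)=1$. The derivative along $Z'$ stays positive on the collar, and the new function equals $m$ on $\partial W$.
\end{proof}

\subsection{The Lagrangian boundary}

\begin{proof}[Proof of Theorem \ref{theorem:foliation}]
The proof has three steps.

\paragraph{Step 1: Interpolating between $\beta$ and $\alpha$.}
Choose numbers with $\max_C\varphi<m_1<m_2<\min_{\partial C^+}\varphi$. Let $h$ be a convex function with $h'=0$ on $(-\infty,m_1]$ and $h'=1$ on $[m_2,\infty)$. Let $\chi$ be a function which is $1$ near $\{\varphi\leq m_2\}$ and $0$ near $\partial C^+$. Put
\begin{equation}
\gamma=\delta'\chi\beta+d^c(h\circ\varphi).
\end{equation}
On $\{\varphi\leq m_2\}$ we have $d_\F\gamma\geq\delta'd_\F\beta>0$. On $\{\varphi\geq m_2\}$ we have $d_\F\gamma=d_\F\alpha+\delta'd_\F(\chi\beta)$, which is positive for small $\delta'>0$. Moreover $\gamma=\delta'\beta$ on $C$, and $\gamma=\alpha$ near $\partial C^+$.

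\paragraph{Step 2: The embedding.}
We apply Moser's argument along the leaves. Let $\gamma_t=(1-t)\gamma+t\alpha$, and define a section $Y_t$ of $\xi$ by $i_{Y_t}d_\F\gamma_t=\gamma-\alpha$. This is a smooth vector field on the compact manifold $C^+$ which vanishes near the boundary. Its flow $\psi_t$ preserves each leaf, and $\frac{d}{dt}\psi_t^\ast\gamma_t=d_\F\,\psi_t^\ast(\gamma_t(Y_t))$. Thus $\psi=\psi_1$ satisfies
\begin{equation}\label{eq:Moser}
\psi^\ast\alpha=\gamma+d_\F f
\end{equation}
for a smooth function $f$ on $C^+$.

Since $\gamma(R)=0$ along $\partial C$, there is an ordinary $1$-form $\tilde\gamma$ on $C$ which restricts to $\gamma$ on $\xi$ and pulls back to zero on $\partial C$. Define
\begin{equation}
\iota:C\rightarrow T^\ast C^+,\qquad\iota(x)=\left(\psi(x),\,(\tilde\gamma+df)_x\circ(d\psi_x)^{-1}\right).
\end{equation}
By (\ref{eq:Moser}) the image lies in $E$, and we take $r$ in Lemma \ref{lemma:Liouville} so large that it lies in the interior of $W$. As $\pi\circ\iota=\psi|_C$, the map $\iota:C\rightarrow W$ is an embedding and a homotopy equivalence. We have $\iota^\ast\lambda=\tilde\gamma+df$, so $L=\iota(\partial C)$ is an exact Lagrangian. By Proposition \ref{proposition:Weinstein}, the completion of $W$ is exact symplectomorphic to a Weinstein manifold $M$. This proves the first assertion.

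\paragraph{Step 3: Gradings.}
Suppose that $\F$ is graded. Extend the given section of $\xi$ over the collar and push it forward by $\psi$. We obtain a nowhere vanishing section $\mathbf{v}$ of $\xi$ on $C^+$ which is transverse to $H=\psi(\partial C)$.

The vertical bundle $\mathcal{V}=\ker d\pi$ is isotropic, with symplectic orthogonal $d\pi^{-1}(\xi)$. Let $\hat\xi\cong\pi^\ast\xi$ be a complement of $\mathcal{V}$ in $d\pi^{-1}(\xi)$. It is a symplectic subbundle. Let $\mathcal{H}\cong\pi^\ast\eta$ be a Lagrangian complement of $\mathcal{V}$ in the symplectic orthogonal of $\hat\xi$. Then
\begin{equation}
TW=\hat\xi\oplus\mathcal{H}\oplus\mathcal{V}\cong\pi^\ast\xi\oplus(\mathcal{H}\otimes\mathbb{C}).
\end{equation}
Since $\eta$ is oriented, $\det_\mathbb{C}TW\cong\pi^\ast\xi$, which $\mathbf{v}$ trivializes.

The Lagrangian $L$ is a section of $\pi$ over $H$, and $H$ is transverse to $\F$. Hence $TL$ projects onto $\mathcal{H}$, and the kernel of this projection is a line lying over $\xi\cap TH$. As $t\rightarrow0$, the symplectic automorphisms $\mathrm{id}\oplus t^{-1}\mathrm{id}\oplus t\,\mathrm{id}$ therefore deform $TL$ through Lagrangian subbundles to $(\xi\cap TH)\oplus\mathcal{H}$. The line $\xi\cap TH$ is nowhere equal to $\R\mathbf{v}$. So the squared phase $L\rightarrow S^1$ of this subbundle omits a value, and the Maslov class vanishes.
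\end{proof}

\section{Lagrangian submanifolds}\label{section:Lag}

\subsection{Suspensions of toral automorphisms}\label{section:suspension}

We remove a periodic orbit from a suspension Anosov flow, along a tube transverse to the weak unstable foliation. In dimension $3$ such tubes are familiar from the work of Franks and Williams \cite{fw}. The $4$-manifold $Y$ below underlies an Inoue surface \cite{in}.

Let $n\in\{2,3\}$. For $n=2$ let $A=\left(\begin{smallmatrix}2&1\\1&1\end{smallmatrix}\right)$. For $n=3$ let $A\in\mathit{SL}_3(\Z)$ be the companion matrix of $t^3-t-1$, which has one real eigenvalue greater than $1$ and two complex eigenvalues of modulus less than $1$. In suitable linear coordinates on $\R^n$,
\begin{equation}
A(x,y)=(e^{\mu}x,e^{-\nu}y),\qquad\mu>0,\quad\mathrm{Re}\,\nu>0,
\end{equation}
where $x$ is real, and $y,\nu$ are real for $n=2$ and complex for $n=3$. The closure of the $x$-axis in $T^n$ is an $A$-invariant subtorus, and the characteristic polynomial of $A$ is irreducible over $\mathbb{Q}$. So every line in the $x$-direction is dense in $T^n$.

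Let $Y$ be the quotient of $T^n\times\R$ by $(q,t)\mapsto(Aq,t-1)$, and let $\F$ be the foliation spanned by $\partial_t$ and $\partial_x$. The form $\theta=e^{\mu t}dx$ descends to $Y$, and we orient the leaves by $d\theta=\mu\,dt\wedge\theta$. Near the circle $\{0\}\times S^1\subset Y$ there are coordinates
\begin{equation}
\bar x=e^{\mu t}x,\qquad\bar y=e^{-\nu t}y,\qquad t\in\R/\Z.
\end{equation}
Put $\rho=\bar x^2+|\bar y|^2$, and choose $\epsilon>0$ so that the tube $\{\rho\leq4\epsilon\}$ is embedded. Define
\begin{equation}
C_n:=Y\setminus\{\rho<\epsilon\},\qquad\partial C_n\cong S^1\times S^{n-1}.
\end{equation}

\begin{lemma}\label{lemma:suspension}
The restriction of $\F$ to $C_n$ is transverse to the boundary, admissible and graded.
\end{lemma}
\begin{proof}
In the tube, $\xi$ is spanned by $\partial_{\bar x}$ and the vector field $T$ with $Tt=1$, $T\bar x=0$ and $T\bar y=-\nu\bar y$. The section $S=\bar x\partial_{\bar x}-\mu^{-1}T$ of $\xi$ satisfies
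\begin{equation}\label{eq:S}
S\rho=2\bar x^2+2\mu^{-1}\mathrm{Re}(\nu)|\bar y|^2>0\quad\text{for }\rho>0.
\end{equation}
Hence $\F$ is transverse to $\partial C_n$, and $-\mu S$ points out of $C_n$. Both $-\mu S$ and the suspension vector field are sections of $\xi$ on which $dt$ equals $1$. Patching them by a partition of unity shows that $\F$ is graded.

In the tube, $\theta=d\bar x-\mu\bar x\,dt$ and $d\theta=\mu\,dt\wedge d\bar x$. Let $\chi_1$ be supported in $\{\rho<4\epsilon\}$ and equal to $1$ on $\{\rho\leq3\epsilon\}$, and put $\theta'=\theta-2d(\chi_1\bar x)$. Then $d\theta'=d\theta$, and on $\{\rho\leq3\epsilon\}$ we have
\begin{equation}
\theta'=-d\bar x-\mu\bar x\,dt=i_Sd\theta.
\end{equation}
Let $\chi$ be a non-decreasing function of $\rho$ which is $0$ for $\rho\leq2\epsilon$ and $1$ for $\rho\geq3\epsilon$, extended by $1$ to $Y$. Put $\beta_0=\chi\theta'|_\xi$. On $\{\rho\leq3\epsilon\}$ we have $d_\F\beta_0=(\chi+S\chi)\,d\theta|_\xi$, which is non-negative by (\ref{eq:S}). Elsewhere $d_\F\beta_0=d\theta|_\xi>0$.

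From any point of $C_n\cap\{\rho\leq3\epsilon\}$ we reach $\{\rho>3\epsilon\}$ within the same leaf by increasing $|\bar x|$. From any point of $C_n$ we reach $\partial C_n$ by following the dense line in the $x$-direction until it first meets $\{\rho=\epsilon\}$. Thus $\F$ is admissible.
\end{proof}

\subsection{Tori}\label{section:tori}

\begin{proof}[Proof of Theorem \ref{theorem:tori}]
Theorem \ref{theorem:foliation} and Lemma \ref{lemma:suspension} give a Weinstein $4$-dimensional domain $W\simeq C_2$, with trivialized canonical bundle, containing an exact torus with vanishing Maslov class. The manifold $C_2$ is the punctured torus bundle with monodromy $A$, which is the exterior of the figure-eight knot.

Since $\pi_1(\partial W)\rightarrow\pi_1(W)$ is onto, a meridian of this knot is represented by a Legendrian knot in $\partial W$. After stabilizations, its rotation number with respect to our trivialization is zero. Attach a Weinstein $2$-handle along it. The trivialization extends over the handle \cite{gom}. The resulting domain $W_2$ is simply connected and acyclic, hence contractible.

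The domain $W_2\times D^\ast S^1$ is homotopy equivalent to $S^1$, and it contains an exact $3$-torus with vanishing Maslov class. Attach a subcritical $2$-handle along an isotropic circle generating the fundamental group. The framings of the symplectic normal bundle of this circle form a torsor over $\pi_1(U(1))$, and for one of them the trivialization of the canonical bundle extends. This gives a contractible $6$-dimensional domain $W_3$.

Every $n\geq2$ is a sum of $2$'s and $3$'s, so products of copies of $W_2$ and $W_3$ give examples in all dimensions. For $n\geq3$ the handles have index at most $n\leq2n-3$, so the boundary is simply connected. The domain is then a ball by the h-cobordism theorem.
\end{proof}

\subsection{Odd-dimensional spheres}\label{section:spheres}

\begin{proposition}\label{proposition:S3}
There is a $4$-manifold with boundary $S^3$ which carries an admissible graded foliation. Consequently Theorem \ref{theorem:main}(ii) holds for $n=3$.
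\end{proposition}
\begin{proof}
We change the boundary of $C_3$ by attaching a flat torus bundle. The torus $\Sigma=\partial C_3\cap\{\bar x=0\}$ splits $\partial C_3=S^1\times S^2$ into two solid tori with a common meridian $\mathfrak{m}$. Identify $\Sigma$ with $\R^2/\Z^2$ so that $\mathfrak{m}=(1,0)$, and put
\begin{equation}
g_1=\begin{pmatrix}1&1\\0&1\end{pmatrix},\qquad g_2=\begin{pmatrix}1&0\\1&1\end{pmatrix},\qquad g=g_1g_2g_1^{-1}g_2^{-1}=\begin{pmatrix}3&-1\\1&0\end{pmatrix}.
\end{equation}

Let $\mathbf{v}$ be a nowhere vanishing section of $\xi$ pointing out of $C_3$, and use it to define the collar, so that $\partial_s=\mathbf{v}$. Along $\Sigma$ the line $\xi\cap T\partial C_3$ is spanned by $\partial_{\bar x}$, so $R$ is transverse to $\Sigma$. The flows of $\partial_s$ and $R$ thus identify a neighborhood of $\Sigma$ in $C_3$ with $Q\times\Sigma$, where $Q=(-\tau,0]\times(-\tau,\tau)$ and the plaques are $Q\times\{\mathrm{pt}\}$. We take it disjoint from the support of $\beta_0$.

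Attach two interlaced bands to $\partial Q$, obtaining a smooth oriented surface $Q'\supset Q$ of genus one. Its boundary is a single arc. Closed up inside $Q$, this arc is the commutator of a free basis of $\pi_1(Q')$. Take the flat $\Sigma$-bundle over $Q'$, trivialized over $Q$, whose holonomies on this basis are $g_1$ and $g_2$. Replacing $Q\times\Sigma$ by this bundle with its horizontal foliation gives a compact oriented manifold $C'\supset C_3$, with a foliation $\F'$ transverse to the boundary. We check the three required properties.

The boundary $\partial C'$ is obtained by cutting $\partial C_3$ along $\Sigma$ and regluing by the holonomy along $\partial Q'$, which is $g^{\pm1}$. The curve $g\mathfrak{m}=(3,1)$ meets $\mathfrak{m}$ once. So the meridians of the two solid tori now meet once, and $\partial C'\cong S^3$.

Extend $\beta_0$ by zero. Every leaf of $\F'$ contains a leaf of $\F|_{C_3}$, so it meets $\{d_\F\beta_0>0\}$. It also contains a complete flow line of $R$ in $\partial C_3$. This flow line leaves $\partial Q\times\Sigma$, so the leaf meets $\partial C'$. Thus $\F'$ is admissible.

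Choose a vector field on $Q'$ with non-degenerate zeros, which points outwards along $\partial Q'$ and equals $\partial_s$ outside a compact set. Its horizontal lift, together with $\mathbf{v}$, is a section of $T\F'$ pointing out of $C'$. This section vanishes transversely along finitely many fibers of the bundle. Each fiber is homologous to $\Sigma$, which bounds a solid torus. Hence the relative Euler class of $T\F'$ is zero in $H^2(C',\partial C';\Z)\cong H_2(C';\Z)$. For an oriented plane bundle this is the only obstruction to extending a nowhere vanishing section from the boundary, so $\F'$ is graded.

The last assertion now follows from Theorem \ref{theorem:foliation}.
\end{proof}

No such example exists in dimensions $n\equiv1$ mod $4$.

\begin{proposition}\label{proposition:Kervaire}
Let $n\geq5$ and $n\equiv1$ mod $4$. Let $M^{2n}$ be any symplectic manifold with $w_2(M)=0$, and let $L\subset M$ be a closed Lagrangian with the $\Z/2$-homology of a sphere. Then $[L]\neq0$ in $H_n(M;\Z/2)$.
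\end{proposition}
\begin{proof}
We use $\Z/2$ coefficients. The normal bundle of $L$ is isomorphic to $TL$. Its Thom space $\mathit{Th}$ has reduced cohomology only in degrees $n$ and $2n$. So the operation of Theorem \ref{theorem:BP} is defined on the Thom class $U$, without indeterminacy.

The diagonal in $L\times L$ also has normal bundle $TL$. The collapse map $L\times L\rightarrow\mathit{Th}$ pulls $U$ back to $u_1+u_2$, where $u_i$ is the top class of the $i$-th factor. There is no indeterminacy on $L\times L$, and $\mathfrak{q}(u_i)=0$ by naturality. Thus $\mathfrak{q}(u_1+u_2)=u_1u_2\neq0$, which forces $\mathfrak{q}(U)\neq0$.

Suppose that $[L]=0$. Then this already holds in a compact connected codimension $0$ submanifold $N\subset M$ containing $L$ in its interior. The collapse map $c:N/\partial N\rightarrow\mathit{Th}$ is an isomorphism on $H^{2n}$. It satisfies $c^\ast U=0$, because $c^\ast U$ is Poincar\'e dual to $[L]$. The operations $\mathit{Sq}^1$ and $\mathit{Sq}^2$ into $H^{2n}(N,\partial N)$ are multiplication by the Wu classes $w_1$ and $w_2+w_1^2$, which vanish. So again there is no indeterminacy, and $0=\mathfrak{q}(c^\ast U)=c^\ast\mathfrak{q}(U)\neq0$, a contradiction.
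\end{proof}

\begin{proof}[Proof of Theorem \ref{theorem:main}(i)]
Since $w_2$ is the reduction of $c_1$, Proposition \ref{proposition:Kervaire} shows that $[L]$ is not divisible by $2$. The group $H_n(M;\Z)$ is free, as $M$ is homotopy equivalent to a finite complex of dimension at most $n$. The claim follows.
\end{proof}

\section{Existence of dilations}\label{section:dilation}

We pass to higher dimensions by taking joins of spheres. The construction can be viewed as a fiber product of two Lefschetz fibrations, each with one critical point. Its wrapped Fukaya category turns out not to depend on the fibers, a phenomenon similar to the one found by Seidel for suspensions \cite{se3}.

\subsection{Joins of Lagrangian spheres}\label{section:join}

For $i=1,2$, let $M_i$ be a Weinstein manifold with $c_1(M_i)=0$, containing a Lagrangian sphere $L_i=S^{n_i}$ of odd dimension $n_i\geq3$. Put $n=n_1+n_2+1$. After adding the differential of a compactly supported function to the Liouville form, a neighborhood $D^\ast L_i$ with its canonical form is a Liouville subdomain of $M_i$. Define
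\begin{equation}\label{eq:Xi}
X_i:=V(M_i,T^\ast L_i)\cup_{T^\ast L_i}T^\ast D^{n_i+1}.
\end{equation}
This is a Weinstein sector with symplectic boundary $M_i$. The part of $L_i\times\R\subset M_i\times\mathbb{C}$ lying in the Viterbo sector, together with the zero section of $T^\ast D^{n_i+1}$, forms a Lagrangian disc $\Theta_i\subset X_i$. Near the boundary it equals $L_i\times[0,\varepsilon)\subset M_i\times T^\ast[0,\varepsilon)$.

Both $X_1\times M_2$ and $M_1\times X_2$ have symplectic boundary $M_1\times M_2$. Glue them:
\begin{equation}\label{eq:M}
M:=(X_1\times M_2)\cup_{M_1\times M_2}(M_1\times X_2),\qquad L:=(\Theta_1\times L_2)\cup(L_1\times\Theta_2).
\end{equation}
By Section \ref{section:sectors}, $M$ is a Weinstein manifold of dimension $2n$, up to deformation. The submanifold $L$ is Lagrangian, and it is diffeomorphic to $\partial(D^{n_1+1}\times D^{n_2+1})=S^n$.

Since $H^1(L_i)=0$, a trivialization of $K_{M_i}$ is homotopic over $D^\ast L_i$ to the standard one, so it extends over $X_i$. The product trivializations on the two halves of $M$ agree along $M_1\times M_2$ up to a constant. Thus $c_1(M)=0$.

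\begin{lemma}\label{lemma:null}
If $[L_1]=0$ and $[L_2]=0$ in integral homology, then $[L]=0$.
\end{lemma}
\begin{proof}
Choose chains $\Gamma_i$ in $M_i\subset\partial X_i$ with $\partial\Gamma_i=L_i=\partial\Theta_i$. The chains $\Gamma_i$ and $\Theta_i$ have even degree, so
\begin{equation}
\partial\left(\Theta_1\times\Gamma_2+\Gamma_1\times\Theta_2-\Gamma_1\times\Gamma_2\right)=\Theta_1\times L_2+L_1\times\Theta_2.
\end{equation}
The three chains on the left lie in $M$, and the right-hand side is the fundamental cycle of $L$.
\end{proof}

\subsection{The wrapped Fukaya category}

\begin{proposition}\label{proposition:Morita}
For $M$ as in (\ref{eq:M}), the category $\W(M)$ is Morita equivalent to $\W(T^\ast S^n)$, and $M$ has a dilation.
\end{proposition}
\begin{proof}
Put $\A_i=\W(M_i)$ and $\B_i=\W(T^\ast L_i)$. The category $\W(T^\ast D^{n_i+1})$ is generated by a cotangent fiber with endomorphism algebra $\K$. The boundary functor $e_i:\B_i\rightarrow\W(T^\ast D^{n_i+1})\simeq\K$ takes a cotangent fiber to a cotangent fiber, so it is nonzero.

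By (W3), the category of the Viterbo sector in (\ref{eq:Xi}) is $\B_i$, and its other boundary component gives a homological epimorphism $v_i:\A_i\rightarrow\B_i$. Applying (W1) to (\ref{eq:Xi}), we find that $\W(X_i)\simeq\K$, and that the boundary functor $\A_i\rightarrow\W(X_i)$ is $e_i\circ v_i$. Applying (W1) and (W2) to (\ref{eq:M}) now gives
\begin{equation}
\W(M)\simeq\A_1\ast\A_2.
\end{equation}
The same two results, applied to the decomposition
\begin{equation}
T^\ast S^n=(T^\ast D^{n_1+1}\times T^\ast L_2)\cup(T^\ast L_1\times T^\ast D^{n_2+1}),
\end{equation}
give $\W(T^\ast S^n)\simeq\B_1\ast\B_2$. The first claim follows from Lemma \ref{lemma:join}.

Hochschild homology and Connes' operator are Morita invariant. By (W4), there is an isomorphism of graded vector spaces $\SH^\ast(M)\cong\SH^\ast(T^\ast S^n)$ which commutes with $\Delta$ up to sign. For odd $n$ we have
\begin{equation}
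\SH^\ast(T^\ast S^n)\cong H_{n-\ast}(\mathcal{L}S^n;\K)\cong\K[x]/(x^2)\otimes\K[y],\qquad|x|=n,\quad|y|=1-n,
\end{equation}
see \cite{cjy}. Hence $\SH^0(T^\ast S^n)$ is spanned by the identity. As $T^\ast S^n$ has a dilation \cite{ss}, the map $\Delta:\SH^1\rightarrow\SH^0$ is surjective for $T^\ast S^n$. It is therefore surjective for $M$, and in particular $1\in\SH^0(M)$ lies in its image.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theorem:main}(ii) and (iii)]
We use induction on $n\equiv3$ mod $4$, starting from Proposition \ref{proposition:S3}. For $n\geq7$, apply the construction of Section \ref{section:join} to examples with $n_1=3$ and $n_2=n-4$. Lemma \ref{lemma:null} gives (ii), and Proposition \ref{proposition:Morita} gives (iii).
\end{proof}

\subsection{Remaining questions}

Theorem \ref{theorem:main} decides, for every odd $n\geq3$, whether the conclusion of Theorem \ref{theorem:Li} holds with no Floer theoretic hypothesis. It also decides, for every odd $n\geq5$, whether property $(\widetilde{\mathrm{H}})$ alone can be removed. Our dilations come from joins, which do not exist in the lowest dimension.

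\begin{question}
Can a Weinstein $6$-manifold with $c_1=0$ and a cyclic dilation contain a null-homologous Lagrangian sphere?
\end{question}

Proposition \ref{proposition:Kervaire} says nothing about odd primes, so the following case of Conjecture \ref{conjecture:primitive} also remains open.

\begin{question}
Let $n\geq5$ and $n\equiv1$ mod $4$. Is the class of a Lagrangian sphere in a Weinstein $2n$-manifold with $c_1=0$ always primitive?
\end{question}

\end{document}
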